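# Hyperbolic cone 3–manifolds with cone angle close to 2π and the shape of Dehn surgery space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct hyperbolic 3–manifolds with one cusp whose hyperbolic Dehn surgery space is not star-shaped. This disproves a conjecture of Cooper, Hodgson and Kerckhoff. On the same manifolds, the space of hyperbolic structures with Dehn surgery singularity has arbitrarily many connected components.

## 1 Introduction

This paper is about the global shape of hyperbolic Dehn surgery space. Let $N$ be an orientable hyperbolic 3–manifold of finite volume with one cusp, with cross-section $T^2$. We denote by $\mathrm{Def}(N)$ the space of incomplete hyperbolic structures on $N$ with Dehn surgery singularity. Each of them has a coefficient in $H_1(T^2;\mathbb R)$, defined up to sign, and these coefficients form the *hyperbolic Dehn surgery space* $\mathcal{HDS}(N)$.

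This set contains a neighborhood of infinity (Thurston [T]), which can be taken of uniform size (Hodgson–Kerckhoff [HK3]). Cooper, Hodgson and Kerckhoff [CHK, Chapter 5] conjectured that it is *star-shaped* about infinity: if it contains $c$, then it contains $tc$ for all $t\ge1$. They also conjectured that the coefficient parametrizes $\mathrm{Def}(N)$ globally, so that $\mathrm{Def}(N)$ would be connected.

Cone structures are locally parametrized by their angles when these are at most $2\pi$ [HK1], and the angles can be decreased to zero when they are at most $\pi$ (Kojima [K]). For larger angles, Yoshida [Y] found a family on a four-component link in $T^2\times I$ that degenerates by a collision of the singular locus while the angles decrease. Beyond $2\pi$, rigidity can fail (Izmestiev [I]). Notice that the degeneration of one family does not exclude any coefficient from $\mathcal{HDS}(N)$, since another family could realize it.

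Our starting point is an idea of Cooper and Porti [CP, Example 1.3 and Proposition 5.4]: singular geodesics that become parallel and merge act as a single geodesic, whose angle defect is the sum of their defects. Two examples explain how we use it.

**Example 1.1** Give cone angle $2\pi(1+\varepsilon)$ to the line of $\mathbb H^3$ with endpoints $\pm1$. At infinity, the developing map is
$$(1+\varepsilon)\coth\big((1+\varepsilon)\operatorname{arcoth}z\big)=z+\frac{2\varepsilon+\varepsilon^2}{3z}+\cdots .$$
When $n$ such lines merge, $\varepsilon$ is replaced by $n\varepsilon$. The first order effect is multiplied by $n$, and the second order effect by $n^2$.

**Example 1.2** Take two disjoint lines at complex distance $D$, with $\operatorname{Re}D>0$. They bound disjoint half-planes, so both can be made singular by cutting and regluing. The resulting structure degenerates when $\operatorname{Re}D\to0$.

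We build a closed geodesic that almost crosses itself several times, as in Example 1.2. Near each crossing it also contains bundles of almost parallel strands. Although there is only one cone angle, these bundles let us prescribe the first two derivatives of $D$ at each crossing.

**Theorem 1.3** *Let $M_0$ be a closed orientable hyperbolic 3–manifold, let $Q_1,\dots,Q_m$ be complex polynomials of degree at most two, and let $b,\beta>0$. There exist a finite cover $M$ of $M_0$, a knot $K\subset M$, a number $0<\eta<\beta$, and holomorphic functions $\widetilde Q_j$ on $\{|z|\le b\}$ with $|\widetilde Q_j-Q_j|<\beta$, such that the following holds for $N=M-K$ and*
$$\Omega=\{\,|z|<b \;:\; \operatorname{Re}\widetilde Q_j(z)>0\text{ for all }j\,\}.$$

1. *There is an open embedding $z\mapsto X_z$ of $\Omega$ in $\mathrm{Def}(N)$, and the meridian $\mu$ of $K$ has complex length $2\pi i(1+\eta z)$ in $X_z$.*
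2. *Every component of $\Omega$ whose closure lies in $\{|z|<b\}$ is mapped onto a component of $\mathrm{Def}(N)$.*
3. *If $\operatorname{Re}\widetilde Q_j(0)<0$ for some $j$, then $\mu\notin\mathcal{HDS}(N)$.*

**Corollary 1.4** *For every $k\geq1$, some finite cover $M$ of $M_0$ contains a knot $K$ with hyperbolic complement $N$ such that:*

1. *$\mathcal{HDS}(N)$ is not star-shaped.*
2. *At least $k$ components of $\mathrm{Def}(N)$ contain a cone structure on $(M,K)$ with angle less than $2\pi$.*

The second assertion concerns the space of structures. We do not prove that its image $\mathcal{HDS}(N)$ is disconnected.

### 1.1 Organization of the paper

Section 2 fixes the notation. In Section 3 we study patterns of lines in $\mathbb H^3$ and the effect of parallel strands, and in Section 4 we find a closed geodesic containing given patterns. This geodesic is made singular in Section 5, away from the crossings. Section 6 computes how the crossings move. They are filled in Section 7, where the proofs are completed.

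## 2 Structures with Dehn surgery singularity

A *tube* of radius $R$ is the quotient of $(0,R]\times\mathbb C$, with metric
$$dr^2+\cosh^2r\,dt^2+\sinh^2r\,d\theta^2,\qquad \zeta=t+i\theta\in\mathbb C,$$
by a lattice of translations in $\zeta$. A hyperbolic structure on $N$ has *Dehn surgery singularity* if a neighborhood of its end is a tube. The lattice defines the complex length $H_1(T^2;\mathbb R)\to\mathbb C$, and the *coefficient* is the class with complex length $2\pi i$. Thus a cone structure on $(M,K)$ with angle $\alpha$ has coefficient $(2\pi/\alpha)\mu$.

The space $\mathrm{Def}(N)$ consists of these structures up to isometries homotopic to the identity. Its topology is given by $C^1$ convergence of developing maps on compact sets. If it is not empty, then $N$ has a complete hyperbolic metric of finite volume [HK2, Lemma 3.8].

**Lemma 2.1** *If $X\in\mathrm{Def}(N)$ has a tube of radius $2R$, then all nearby structures have a tube of radius $R$. The space $\mathrm{Def}(N)$ is Hausdorff, and the conjugacy class of the holonomy is locally injective near a structure with non-elementary holonomy.*

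*Proof.* The torus $\{r=R\}$ of $X$ gives a torus in a nearby structure $X'$ that develops at distance $R$ from the axis of the peripheral holonomy. Let $Y\cong T^2\times[0,\infty)$ be the part of $X'$ beyond this torus.

The distance to the axis defines a function $r$ on $Y$. It tends to zero at the end and has no critical points where it is positive. Hence all its ascending gradient lines reach $\partial Y$, and $\{r>0\}$ is a tube. For small $t$ the set $\{0<r<t\}$ is connected, so it is the tubular end of $X'$. Therefore $r$ has no zeros and $Y$ is a tube.

The complements of these tubes are compact, converge to that of $X$, and determine the structures. So limits are unique, by the Arzelà–Ascoli theorem. Local injectivity follows from the Ehresmann–Thurston theorem [CEG]. ∎

### 2.1 Flat connections

We view elements of $\mathfrak g=\mathfrak{sl}_2(\mathbb C)$ both as Killing fields and as quadratic vector fields on $\widehat{\mathbb C}$. For the line $\ell$ oriented from $c^-$ to $c^+$, set
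$$V_\ell(z)=V[c^-,c^+](z)=\frac{(z-c^-)(c^+-z)}{c^+-c^-}.$$
Then $\exp(\zeta V_\ell)$ has axis $\ell$ and complex length $\zeta$. We write $\perp$ for the projection onto the orthogonal complement of $V_\ell$ for the Killing form.

Let $E$ be the flat bundle of Killing fields on a hyperbolic manifold, with its usual Hermitian metric. Let $\omega$ be an $E$–valued 1–form of class $C^1$ which is *flat*, that is, $d\omega+\frac12[\omega,\omega]=0$. On the universal cover $\omega=\Phi^{-1}d\Phi$, with $\Phi$ valued in $\mathrm{PSL}_2(\mathbb C)$. The map $x\mapsto\Phi(x)\operatorname{dev}(x)$ is equivariant for a new holonomy. It is a developing map in each of the following cases.

- The norm $|\omega|$ is small.
- $\omega=\varphi V_\ell$ off $\ell$, where $\varphi$ is a closed complex form and $\varphi(\partial_t)$, $\varphi(\partial_\theta)$ are small. The map is then $(r,\zeta)\mapsto(r,\zeta+\int\varphi)$.

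Fix a smooth function $\nu\ge0$ on the circle, supported in $(-\frac1{10},\frac1{10})$ and with integral $2\pi$. Given a half-plane $P_\ell$ bounded by $\ell$, measure $\theta$ from $P_\ell$ and put $\sigma_\ell=i\nu(\theta)\,d\theta$. This form is supported in the *wedge* $\{|\theta|\le\frac1{10}\}$.

We can now make Example 1.2 precise. Let $W$ generate the translations along a line that meets $A$ orthogonally at $o$, and let $B=\exp(DW)A$. Let $P_A$ be the half-plane leaving $A$ in the direction $-W$, and $P_B$ the one leaving $B$ in the direction $W$. If $\operatorname{Re}D>0$, the two wedges are disjoint. For small $\varepsilon\in\mathbb C$, the flat form
$$\varepsilon(\sigma_AV_A+\sigma_BV_B)$$
then defines a hyperbolic structure $Y(D,\varepsilon)$ on $\mathbb H^3-(A\cup B)$. Both meridians have complex length $2\pi i(1+\varepsilon)$.

## 3 Patterns of lines

**Definition 3.1** A *pattern* is a finite set of oriented lines $\ell$, each bounding a half-plane $P_\ell$, such that:

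1. Two of them, $A$ and $B$, are as above with $D$ close to $i\pi/2$. Here $\operatorname{Re}D$ may have any sign.
2. The other half-planes are at distance more than $2$ from $o$. Their closures in $\overline{\mathbb H}{}^3$ are disjoint from each other and from those of $P_A$ and $P_B$.
3. The ideal arcs $\tau_\ell$ of the half-planes avoid $\infty$.

The arcs $\tau_\ell$ are pairwise disjoint. We orient $\tau_\ell$ from $c^-$ to $c^+$, and for a function $g$ on $\tau_\ell$ we put
$$\mathcal C_\ell g(z)=\int_{\tau_\ell}\frac{g(y)\,dy}{z-y},\qquad 
\mathcal R_\ell g=V_\ell'\,g+g(c^-)\frac{\partial V_\ell}{\partial c^-}+g(c^+)\frac{\partial V_\ell}{\partial c^+}.$$
Label the sides of $\tau_\ell$ so that $(\mathcal C_\ell g)^+-(\mathcal C_\ell g)^-=2\pi i g$. The function $\mathcal R_\ell g$ vanishes at $c^\pm$, and it vanishes identically if $g$ is constant. Define
$$f_1=\sum_\ell\mathcal C_\ell V_\ell,\qquad f_2=\sum_\ell\mathcal C_\ell\mathcal R_\ell f_1,\tag{1}$$
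where on $\tau_\ell$ we use the mean of the two boundary values of $f_1$. The integrands are Hölder and vanish at the endpoints, so $f_1$ and $f_2$ have well defined values there.

Let $a_1,\dots,a_4$ be the endpoints of $A$ and $B$. Let $\Lambda$ be the complex distance, seen as a holomorphic function of the four endpoints, with values near $i\pi/2$. We define the numbers $d_0,d_1,d_2$ of the pattern by
$$\Lambda\big((a_i+\varepsilon f_1(a_i)+\varepsilon^2f_2(a_i))_{i}\big)=d_0+d_1\varepsilon+d_2\varepsilon^2+O(\varepsilon^3).$$
They depend continuously on the pattern, and $d_0=D$. The next lemma explains their meaning.

**Lemma 3.2** *Let $f^\varepsilon$ be a continuous family of continuous maps from the sphere cut along the arcs to $\widehat{\mathbb C}$, holomorphic in $z$ and in $\varepsilon$, with $f^0=\mathrm{id}$. Assume that the only pole is $\infty$, that $f^\varepsilon=z+O(1/z)$, and that on each arc*
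$$(f^\varepsilon)^+=\exp\big(2\pi i\varepsilon\,V[f^\varepsilon(c^-),f^\varepsilon(c^+)]\big)\circ(f^\varepsilon)^-.\tag{2}$$
*Then $f^\varepsilon=z+\varepsilon f_1+\varepsilon^2f_2+O(\varepsilon^3)$.*

*Proof.* Write (2) as $\exp(-\pi i\varepsilon V)\circ(f^\varepsilon)^+=\exp(\pi i\varepsilon V)\circ(f^\varepsilon)^-$ and expand. The coefficient of $\varepsilon$ in $f^\varepsilon$ vanishes at $\infty$ and has jump $2\pi iV_\ell$ on $\tau_\ell$. By Cauchy's formula it is $f_1$. The coefficient of $\varepsilon^2$ then has jump $2\pi i\mathcal R_\ell f_1$, so it is $f_2$. ∎

### 3.1 Adding parallel strands

Choose $z_0\in\mathbb C$ off the arcs such that
$$H=\sum_i\frac{\partial_i\Lambda}{a_i-z_0}\neq0.$$
This excludes only finitely many points. For small $s\in\mathbb C^*$ and much smaller $u>0$, a *bundle* consists of the $n$ lines with endpoints $z_0\pm s+iksu$, $k=1,\dots,n$. Their half-planes are the vertical half-discs below them. Adding a bundle to a pattern gives a pattern.

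**Lemma 3.3** *In the limit $u\to0$, adding a bundle changes $d_1$ by $n\kappa(s)$, where $\kappa(s)=\frac23Hs^2+O(s^4)$ is holomorphic. It changes $d_2$ by*
$$\tfrac13Hn^2s^2+O(n|s|^2+n^2|s|^4).$$
*The estimates are independent of $n$ and locally uniform in the original pattern.*

*Proof.* For the arc $[-1,1]$ we have $V=(1-z^2)/2$ and
$$F:=\mathcal CV=V\log\frac{z+1}{z-1}+z=\frac2{3z}+O(z^{-3}).$$
On the arc, $\mathcal RF=V-xV\log\frac{1+x}{1-x}$. This function is even and has integral $\frac13$. Thus
$$G:=\mathcal C\mathcal RF=\frac1{3z}+O(z^{-3}),$$
in agreement with Example 1.1. For the arc $[z_0-s,z_0+s]$ the corresponding functions are $F_s=sF(\frac{z-z_0}s)$ and $G_s=sG(\frac{z-z_0}s)$.

As $u\to0$, the bundle adds $nF_s$ to $f_1$, which gives the first assertion.

The function $f_2$ is a sum over ordered pairs of lines. Given two distinct arcs of the bundle, each lies on the opposite side of the other. Their two terms therefore use the two boundary values of $F_s$, and add up to $2G_s$ in the limit. So the pairs inside the bundle contribute $n^2G_s$, as a single line with parameter $n\varepsilon$ would.

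Each mixed pair contributes $O(s^2)$ at the points $a_i$. Indeed, $F_s$ is $O(s^2)$ in $C^1$ on the old arcs. On a new arc, which has length $2|s|$, the operator $\mathcal R$ applied to the old $f_1$ is $O(s)$, because $\mathcal R$ kills constants.

Finally, $d_2=d\Lambda(f_2)+\frac12d^2\Lambda(f_1,f_1)$. ∎

**Proposition 3.4** *Given $q\in\mathbb C$, there are patterns $Z$ with $d_0=i\pi/2$, $d_1=0$, and $d_2$ arbitrarily close to $q$. In addition, the image under $(d_0,d_1)$ of any neighborhood of $Z$ is a neighborhood of $(i\pi/2,0)$.*

*Proof.* Start with $A$ and $B$ at complex distance $i\pi/2$, and add a single line $\ell_0$ as in Lemma 3.3. Its contribution to $d_1$ is a non-constant holomorphic function of its parameter $s$, and it does not depend on the other added lines. Hence any small change of $d_1$ can be achieved by moving $\ell_0$ slightly. By Hurwitz's theorem, this remains true after a small motion of $B$. This will give the last assertion.

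The function $\kappa$ takes all small values. So for large $n$ we can solve $n\kappa(s)=-d_1$ at a second point $z_0$. We add this bundle, unless $d_1$ is already zero, and correct with $\ell_0$ to get $d_1=0$.

At a third point, add a bundle with $\frac13Hn^2s^2=q-d_2$, unless $d_2=q$. Let $n\to\infty$, with $u$ small enough in terms of $n$. Then $ns^2\to0$ and $n^2s^4\to0$. The change of $d_1$ tends to zero, and it is corrected with $\ell_0$. The new value of $d_2$ tends to $q$. ∎

## 4 A closed geodesic containing given patterns

**Proposition 4.1** *Let $Z_1,\dots,Z_m$ be patterns and let $\lambda>0$. For every $R$ there are a finite cover $M=\Gamma\backslash\mathbb H^3$ of $M_0$ and a primitive closed geodesic $\gamma\subset M$ with the following properties.*

1. *For each $j$, some lifts of $\gamma$ form an isometric image of a pattern $1/R$–close to $Z_j$. We call these images and their $\Gamma$–translates* copies. *The points $o$ of the copies are more than $2R$ apart.*
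2. *If a ball of radius $R$ meets two lifts of $\gamma$, then all the lifts that it meets belong to one copy.*
3. *For every $p\in M$, we have $\int_\gamma e^{-2\lambda d(p,\gamma(t))}dt\le C$.*

*The constant $C$ is independent of $R$ and locally uniform in the patterns.*

*Proof.* We connect frames by long segments, as in Kahn–Marković [KM]. Let $\Gamma_0=\pi_1M_0$. Place all patterns at the same point $o$, and list their lines as $\ell_1,\dots,\ell_k$, with indices modulo $k$. Choose a frame $x_i\in\mathrm{PSL}_2(\mathbb C)$ tangent to $\ell_i$.

The frame flow $a_t$ of $M_0$ is mixing [HM]. So for large $L$ there are $g_i\in\Gamma_0$ with
$$x_ie_ia_L=g_ix_{i+1}e_i',$$
where $e_i,e_i'\to1$ as $L\to\infty$. By the closing lemma, the axis of the cyclic product $g_ig_{i+1}\cdots g_{i-1}$ converges to $\ell_i$.

Consider the graph with one vertex for each pattern, and with one edge of length $L$, labelled $g_i$, from the pattern of $\ell_i$ to that of $\ell_{i+1}$. The labels map its fundamental group onto a subgroup $\Gamma_1\subset\Gamma_0$. They also map its universal covering tree equivariantly to $\mathbb H^3$, with vertices going to translates of $o$.

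The edges go to segments of length $L+O(1)$. The angles between these segments are bounded below, because the endpoints of the lines in a pattern are distinct. For large $L$ the map is therefore a quasi-isometric embedding, with constants independent of $L$.

The circuit $g_1\cdots g_k$ runs once over each edge. Its lifts to the tree are lines with no common edge. Their images stay at bounded distance from the $\Gamma_1$–translates of the axis of $g_1\cdots g_k$. Let $\mathcal A$ be the union of these translates. For $L\gg R$, two lines of $\mathcal A$ can meet a ball of radius $R$ only near a common vertex. Thus $\mathcal A$ satisfies (1) and (2). Counting in the tree, the length of $\mathcal A$ inside any ball of radius $t$ is at most $C(1+t)(2k)^{Ct/L}$. For large $L$ this is at most $C'e^{\lambda t}$.

The group $\Gamma_1$ acts cocompactly on $\mathcal A$, and it is separable in $\Gamma_0$ by Agol [A]. Hence for any $R'$ there is a finite index subgroup $\Gamma\supset\Gamma_1$ such that $d(g\mathcal A,\mathcal A)>R'$ for all $g\in\Gamma-\Gamma_1$. Let $\gamma$ be the image of $\mathcal A$ in $M$. It is primitive because the circuit is, and (1) and (2) hold for large $R'$.

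A ball of radius $R'/2$ meets at most one translate of $\mathcal A$, so its contribution to (3) is bounded. The rest of $\gamma$ contributes at most $e^{-\lambda R'}\operatorname{length}(\gamma)$, which is less than $1$ for large $R'$. ∎

## 5 Deformation away from the crossings

We fix patterns with $d_0=i\pi/2$. We apply Proposition 4.1 to patterns close to them, with $R$ large. *All constants below depend only on $M_0$ and on the fixed patterns.*

For $E$–valued forms on $M$, or on a subdomain, we use the norm
$$\|\xi\|^2=\sup_{p\in M}\int e^{-2\lambda d(p,x)}\sum_{k\le3}|\nabla^k\xi|^2\,dx .$$
By the Sobolev inequalities on unit balls, it controls the $C^1$ norm and satisfies $\|[\xi,\xi']\|\le C\|\xi\|\|\xi'\|$.

**Lemma 5.1** *There is $0<\lambda\le\frac12$, depending only on $M_0$, such that every closed form $c$ of positive degree on $M$ has a primitive $\xi$ with $\|\xi\|\le C\|c\|$.*

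*Proof.* The Laplacian on $E$–valued forms has a positive lower bound, in all degrees and uniformly over the finite covers of $M_0$ (Matsushima–Murakami [MM]; see also [BV, Lemma 4.1]). By local elliptic estimates, $d+d^*\colon H^4\to H^3$ has a uniformly bounded inverse.

Following Combes–Thomas [CT], conjugate this operator by $e^{-\lambda h}$. Here $h$ is at bounded distance from $d(p,\cdot)$ and has bounded derivatives. The operator changes by a term of order zero and norm $O(\lambda)$, so its inverse stays bounded for small $\lambda$. Take $\xi=(d+d^*)^{-1}c$. ∎

We use this $\lambda$ in Proposition 4.1. Around each of the $m$ crossings $o$ we consider the *ball* of radius $1$, the *inner ball* of radius $\frac12$, and the *shell* between them. Let $M^*$ be the complement of the inner balls.

Fix a small $r_0$, so that the $2r_0$–neighborhoods of the lifts of $\gamma$ are disjoint outside the inner balls. Let $T$ be the $r_0$–neighborhood of $\gamma$, and let $U$ be the union of $T$ and the balls. The fields $V_\ell$ define a parallel section $V$ on $T\cap M^*$.

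On each ball fix a function $\psi$ with bounded derivatives. On the shell, we require it to be $0$ near the wedge and the $r_0$–neighborhood of $A$, and $1$ near those of $B$.

**Definition 5.2** A 1–form on $M^*$ is *adapted* if it takes values in $\mathbb CV$ on $T$ and equals $\delta_j\,d\psi\,W$ on the $j$th shell, for some $\delta_j\in\mathbb C$. A section is *adapted* if it takes values in $\mathbb CV$ on $T$ and vanishes on the shells.

**Lemma 5.3**

1. *If $c$ is a closed 2–form on $M$ that vanishes on $U$, then $c=d\xi$ on $M^*$, with $\xi$ adapted and $\|\xi\|\le C\|c\|$.*
2. *If $\xi$ is a closed adapted 1–form, then $\xi=df$, with $f$ adapted and $\|f\|\le C\|\xi\|$.*

*Proof.* (1) The primitive $\xi_0$ given by Lemma 5.1 is closed on $U$. Normalize a lift $\ell$ to be the line $(0,\infty)$. On its $r_0$–neighborhood write $\xi_0^\perp=\xi_-\partial_z+\xi_+z^2\partial_z$. At height $e^t$, the norms of $\partial_z$ and $z^2\partial_z$ are comparable to $e^{-t}$ and $e^t$. So $\xi_0^\perp$ has a unique bounded primitive $f_\ell$ orthogonal to $V_\ell$. Along $\ell$ it is
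$$f_\ell(t)=\Big(\int_{-\infty}^t\xi_-\Big)\partial_z-\Big(\int_t^{\infty}\xi_+\Big)z^2\partial_z .$$
By uniqueness, the $f_\ell$ are equivariant. We also have $|f_\ell(t)|\le C\int e^{-|t-t'|}|\xi_0(t')|\,dt'$. Since $\lambda<1$, this convolution is bounded in our weighted norm.

On a ball write $\xi_0=dF$ with $F(o)=0$. The differences $k_A=f_A-F^\perp$ near $A$ and $k_B=f_B-F^\perp$ near $B$ are constant. As $V_A,V_B,W$ is a basis of $\mathfrak g$, there are unique $k\in\mathfrak g$ and $\delta\in\mathbb C$ with
$$k-k_A\in\mathbb CV_A,\qquad k-\delta W-k_B\in\mathbb CV_B .$$
Put $f=F+k-\delta\psi W$ on the shell. Then $f^\perp=f_\ell$ where the shell meets $T$.

Extend $f$ to $T\cap M^*$ by keeping $f^\perp=f_\ell$, and extending and cutting off its $V$ component. Then extend it to $M^*$. Both steps use local $H^4$ extension operators on uniformly Lipschitz domains. The form $\xi=\xi_0-df$ is as required.

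(2) Subtract from $\xi$ the differentials of cutoffs of the sections $\delta_j\psi W$. The result vanishes near the inner balls, so it extends to a closed form on $M$. By Lemma 5.1, $\xi=df$ on $M^*$ with $\|f\|\le C\|\xi\|$.

On a shell, $f=k+\delta\psi W$ for a constant $k$. The section $f^\perp$ is parallel on $T\cap M^*$, and its values agree on the two sides of each inner ball. It therefore extends to a parallel section along all of $\gamma$. Since the holonomy of $\gamma$ is loxodromic, this section is zero.

Thus $k\in\mathbb CV_A$ and $k+\delta W\in\mathbb CV_B$. This forces $k=0$ and $\delta=0$. ∎

Choose a unit normal field along $\gamma$, with bounded derivatives, that points into $P_A$ and $P_B$ within distance $2$ of each crossing. Define the closed forms $\sigma_\ell=i\nu(\theta)d\theta$ by measuring $\theta$ from this field. Let $\chi_\ell$ be equivariant cutoffs, equal to $1$ on the $r_0$–neighborhood of $\ell$ and on the balls crossed by $\ell$, and supported near these sets. Put
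$$\alpha=\sum_\ell\chi_\ell\,\sigma_\ell V_\ell .$$

**Proposition 5.4** *There is $\varepsilon_0>0$ and a holomorphic family of flat forms $\omega=\varepsilon\alpha+\xi(\varepsilon)$ on $M^*-\gamma$, for $|\varepsilon|\le\varepsilon_0$, where $\xi(\varepsilon)$ is adapted and $\|\xi(\varepsilon)\|\le C|\varepsilon|$.*

*Proof.* We use the power series method of Kodaira, Spencer and Kuranishi. The form $d\alpha$ vanishes on $U-\gamma$, so it extends by zero to $M$. Its norm is bounded by Proposition 4.1(3). Lemma 5.3 gives an adapted $\xi_1$ such that $\omega_1=\alpha+\xi_1$ is closed.

Inductively, set
$$c_k=-\tfrac12\sum_{0<i<k}[\omega_i,\omega_{k-i}].$$
This form is closed by the Jacobi identity. Each bracket vanishes on $T$, where all values lie in $\mathbb CV$. It also vanishes on the shells, where $\sigma_A$, $\sigma_B$ and $d\psi$ have disjoint supports. So $c_k$ extends by zero to $M$, and Lemma 5.3 gives an adapted $\omega_k$ with $d\omega_k=c_k$.

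Let $\chi$ be a cutoff equal to $1$ off $U$ and to $0$ near $\gamma$ and the inner balls. The brackets do not change if each $\omega_i$ is replaced by $\chi\omega_i$. Thus $n_1=\|\chi\omega_1\|$ and $n_k=\|\omega_k\|$, for $k\geq 2$, satisfy
$$n_1\le C,\qquad n_k\le C\sum_{0<i<k}n_in_{k-i}.$$
Comparing with the Catalan numbers, $n_k$ grows at most exponentially. Take $\omega=\sum\varepsilon^k\omega_k$. ∎

On the $j$th shell we now have
$$\omega=\varepsilon(\sigma_AV_A+\sigma_BV_B)+\delta_j(\varepsilon)\,d\psi\,W.\tag{3}$$
We may normalize $\Phi$ to take values in $\exp(\mathbb CV_A)$ near $A$. It then takes values in $\exp(\delta_jW)\exp(\mathbb CV_B)$ near $B$. So the two strands develop to $A$ and $B'=\exp(\delta_jW)B$. Their complex distance is
$$D_j(\varepsilon)=D_j(0)+\delta_j(\varepsilon).$$
These functions are holomorphic and uniformly bounded on $\{|\varepsilon|\le\varepsilon_0\}$. In the next two sections we shall decrease $\varepsilon_0$ finitely many times.

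## 6 Behavior at infinity

As $R\to\infty$, the deformation converges to a deformation of $\mathbb H^3$ that is singular along one pattern. We show that it does not change the conformal structure at infinity. Deformations of cone manifolds with this boundary condition were studied by Bromberg [B].

**Proposition 6.1** *As $R\to\infty$, the first three Taylor coefficients of $D_j(\varepsilon)$ converge to the numbers $d_0,d_1,d_2$ of $Z_j$.*

*Proof.* Lift $\omega$ to $\mathbb H^3$, centered at a copy of the $j$th pattern. Along a subsequence, $D_j$ converges, and $\omega$ converges in $C^1_{loc}$ to a holomorphic family of flat forms. It is enough to identify the coefficients of every such limit, for which we keep the same notation.

The limit is defined off the lines of $Z_j$ and one inner ball. It satisfies (3), and it has the form $\varphi V_\ell$ on the $r_0$–neighborhood of each line. Outside these neighborhoods,
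$$|\omega|\le C|\varepsilon|,\qquad\int e^{-d(o,x)}|\omega|^2\,dx<\infty.\tag{4}$$

Remove the half-planes $P_\ell$ as well. The fundamental group of what remains is generated by a loop in the shell that separates the two wedges. By (3) this loop has trivial holonomy, so $\Phi$ is single valued. Near $\ell$ it takes values in a coset $g_\ell\exp(\mathbb CV_\ell)$. Across $P_\ell$ it is multiplied on the left by $g_\ell\exp(2\pi i\varepsilon V_\ell)g_\ell^{-1}$.

**Claim** *The map $x\mapsto\Phi(x)x$ extends to a map $f^\varepsilon$ of the cut sphere, continuous in $(z,\varepsilon)$ and holomorphic in each variable. It sends each endpoint $c$ of $\ell$ to $g_\ell(c)$.*

We work in the upper half-space, continuing $\Phi$ across the half-planes when needed. Take a point $(z,h_0)$ such that (4) applies on the vertical segment below it. Put $g=\Phi(z,h_0)^{-1}\Phi(z,h)$ and $Y=\omega(h\partial_h)$. Then $|Y(z)|/h$, $|Y'(z)|$ and $h|Y''(z)|$ are $O(\varepsilon)$.

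Let $q=hg''(z)/g'(z)$. Since $g$ is a Möbius transformation, at the point $z$ we have
$$h\partial_hg=g'Y,\qquad h\partial_h\log g'=Y'+\frac{qY}h,\qquad h\partial_hq=q+hY''+qY'+\frac{q^2Y}{2h}.$$
As $h$ decreases from $h_0$, the last equation keeps $q=O(\varepsilon)$. For small $\varepsilon_0$, the second one gives $|g'(z)|\le(h_0/h)^{1/4}$. By the first one, $g(z)$ converges as $h\to0$ to a point $z+O(\varepsilon h_0)$. The image of $(z,h)$ under $g$ has the same limit, because $q$ is bounded and $hg'(z)\to0$.

The convergence is locally uniform. So away from the endpoints $f^\varepsilon$ exists, is continuous, and is holomorphic in $\varepsilon$. Near $\infty$ we use another coordinate.

Locally, the $\bar z$ derivative of $z\mapsto\Phi(z,h)(z)$ is bounded by $Ch^{-1/4}|\omega(z,h)|$. By (4), $h^{-2}|\omega|^2$ is locally integrable up to $h=0$ for the Euclidean volume. So this derivative tends to zero in $L^2_{loc}$ along a sequence $h\to0$. Hence $f^\varepsilon$ is holomorphic in $z$.

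Finally, let $z$ be close to an endpoint $c$ of $\ell$, and take $h_0=|z-c|$. The point $(z,h_0)$ is at bounded distance from $\ell$. Thus $\Phi(z,h_0)=g_\ell\exp(\zeta V_\ell)\exp(Y_0)$, where $|\zeta|\le C|\varepsilon\log h_0|$ and $Y_0$ has norm $O(\varepsilon)$ at $(z,h_0)$. It follows that
$$f^\varepsilon(z)=g_\ell\exp(\zeta V_\ell)\big(z+O(\varepsilon h_0)\big).$$
This is at spherical distance $O(h_0^{1/2})$ from $g_\ell(c)$, and the claim is proved.

By the claim, $f^\varepsilon$ satisfies (2), and $D_j(\varepsilon)=\Lambda(f^\varepsilon(a_1),\dots,f^\varepsilon(a_4))$. For $\varepsilon$ near zero, $f^\varepsilon$ is uniformly close to the identity. After composing with a holomorphic family of Möbius transformations, its only pole is $\infty$ and $f^\varepsilon=z+O(1/z)$. Now apply Lemma 3.2. ∎

## 7 Filling the crossings

Assume that $|\varepsilon|<\varepsilon_0$ and $\operatorname{Re}D_j(\varepsilon)>0$ for all $j$. By Section 2.1, $\omega$ defines a hyperbolic structure on $M^*-\gamma$.

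On the $j$th ball consider the map
$$\Psi(x)=\exp(\delta_j\psi(x)W)\,x .$$
It is $C^1$–close to the inclusion, hence an embedding. On the shell, it is the identity near the wedge of $A$, and it is an isometry taking the wedge of $B$ to that of $B'$. By (3), the structure on the shell is the pull-back of $Y(D_j(\varepsilon),\varepsilon)$ by $\Psi$. We use the same pull-back on the whole ball.

Let $K$ be the knot obtained from $\gamma$ by replacing its two strands in each ball by $\Psi^{-1}(A\cup B')$. The small values of $\delta_j$ with $\operatorname{Re}(D_j(0)+\delta_j)>0$ form a convex set. So all these knots are isotopic, and we identify their complements continuously with a single manifold $N$.

Near $K$ the developing map has the form $(r,\zeta)\mapsto(r,\zeta+\int\varphi)$, so the end is a tube. We obtain a continuous family $X(\varepsilon)\in\mathrm{Def}(N)$ in which the meridian has complex length $2\pi i(1+\varepsilon)$. The holonomy $\rho_\varepsilon$ is holomorphic in $\varepsilon$. It is non-elementary, because $A$ and $B'$ are axes of loxodromic elements.

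The local rigidity theorems of [HK1, HK3] do not cover this family, since $\varepsilon$ is complex and the tubes are thin. We replace them by the following lemma.

**Lemma 7.1** $\dim H^1(N;\operatorname{Ad}\rho_\varepsilon)\le1$.

*Proof.* On $M^*-\gamma$ the differential of this local system is $d_\omega=d+[\omega,\cdot\,]$. Take a regular neighborhood of $K$ that agrees with $T$ in $M^*$. The longitude is loxodromic, so $V^\perp$ has no cohomology on the peripheral torus. Hence every class has a representative $\xi$ equal to $\varphi V$ on this punctured neighborhood, with $\varphi$ closed. We show that the class vanishes if $\varphi$ has period zero on the meridian.

We first make $\xi$ adapted, by subtracting differentials of sections that take values in $\mathbb CV$ near $K$. As the period is zero, we may assume that $\xi$ vanishes on the neighborhoods of the two strands in each ball.

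The ball minus its strands retracts to these two punctured neighborhoods joined by an arc. So its first cohomology relative to them is $\mathfrak g$. In the model $Y(D_j,\varepsilon)$ it is represented by the forms $d\psi'\,Y$, $Y\in\mathfrak g$. Here $\psi'$ agrees with $\psi\circ\Psi^{-1}$ on the shell, and it is $0$ or $1$ near the whole wedge and neighborhood of $A$ or $B'$, respectively. The forms $d\psi'\,V_A$ and $d\psi'\,V_{B'}$ have primitives $(\psi'-1)V_A$ and $\psi'V_{B'}$ of the allowed kind. So we can make $\xi$ a multiple of $d\psi\,W$ on each shell.

On each segment of $T$ between two shells, $\varphi$ has a primitive that is constant at both ends. Replace it by a function of $t$ alone with the same constants. Now $\xi$ extends across $\gamma$ and is adapted.

The form $d\xi=-[\omega,\xi]$ vanishes on $U$ and has norm at most $C|\varepsilon|\|\xi\|$. By the two parts of Lemma 5.3, $\xi=\xi'+df$, where $\xi'$ and $f$ are adapted and
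$$\|\xi'\|\le C|\varepsilon|\|\xi\|,\qquad\|f\|\le C\|\xi\|.$$
Then $\xi-d_\omega f=\xi'-[\omega,f]$ is adapted and $d_\omega$–closed. For small $\varepsilon_0$ its norm is at most $\frac12\|\xi\|$.

Iterating and summing the sections $f$, we see that $\xi$ is $d_\omega$–exact on $M^*-\gamma$. Since $\pi_1(M^*-\gamma)\to\pi_1N$ is onto, the class is zero. ∎

**Lemma 7.2** *If $\operatorname{Re}D_j(0)<0$ for some $j$, then $\mu\notin\mathcal{HDS}(N)$.*

*Proof.* Otherwise $K$ is a geodesic in some smooth hyperbolic structure on $M$. By Mostow rigidity, a homeomorphism of $M$ homotopic to the identity takes $K$ to a geodesic of the given metric. This geodesic must be $\gamma$. The homeomorphism has a lift at bounded distance from the identity. Extend this lift by the identity outside the ball model, to get a homeomorphism of $S^3$.

Let $A$ and $B$ be the lines at a lift of the $j$th crossing. Let $\widehat A$ and $\widehat B$ be the lifts of $K$ with the same endpoints. Close both pairs by the same disjoint arcs outside the ball model. Our homeomorphism takes one oriented link to the other, so their linking numbers agree.

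On the other hand, move all the $\delta_i$ linearly from $0$ to values that define $K$. Then $\operatorname{Re}(D_j(0)+\delta_j)$ changes sign once, and the two curves cross once, transversally. They have no other ball in common. So the linking numbers differ by one, a contradiction. ∎

*Proof of Theorem 1.3.* Write $Q_j=q_{j0}+q_{j1}z+q_{j2}z^2$. By Proposition 3.4, fix patterns with
$$d_0=i\pi/2,\qquad d_1=0,\qquad b^2|d_2-q_{j2}|<\beta/2.$$
This determines $\varepsilon_0$ and the bounds of Section 5. For small $\eta$, the same proposition gives patterns $Z_j$ with
$$d_0=i\pi/2+\eta^2q_{j0},\qquad d_1=\eta\,q_{j1},$$
which converge to the fixed ones as $\eta\to0$. Apply the construction to the $Z_j$, and put
$$\widetilde Q_j(z)=\frac{D_j(\eta z)-i\pi/2}{\eta^2},\qquad X_z=X(\eta z).$$
By the Cauchy estimates, the terms of degree at least three in $\widetilde Q_j$ add up to $O(\eta)$ on $\{|z|\le b\}$, uniformly in $R$. We choose first $\eta$ small, and then $R$ large. Proposition 6.1 gives $|\widetilde Q_j-Q_j|<\beta$.

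The map $z\mapsto X_z$ is continuous on $\Omega$, and it is injective because the meridian length determines $z$. By Lemma 7.1, the representation variety has Zariski tangent space of dimension at most four at $\rho_{\eta z}$. Locally it is therefore the four-dimensional manifold of conjugates of the $\rho_\varepsilon$. By Lemma 2.1, every structure near $X_z$ is $X_{z'}$ for some $z'$ near $z$. This proves (1).

Let $\Omega'$ be a component as in (2). Its image is open and connected, and we check that it is closed. Suppose that $X_{z_n}\to X$ with $z_n\in\Omega'$. We may assume that $z_n\to z$, where $|z|<b$. By Lemma 2.1, the $X_{z_n}$ contain tubes of a fixed radius $r$.

The common perpendicular of $A$ and $B'$ leaves the singularity radially and returns to it after length $\operatorname{Re}D_j(\eta z_n)$. This length is therefore at least $r$, for every $j$. Thus $z\in\Omega$, hence $z\in\Omega'$ and $X=X_z$. This proves (2).

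Assertion (3) is Lemma 7.2. ∎

*Proof of Corollary 1.4.* Apply Theorem 1.3 with $b=k+1$, $\beta=1/(100b)$ and
$$Q_j(z)=(z-j)^2-\tfrac1{16},\qquad j=-k,\dots,k.$$
For $-k\le j<k$, the point $j+\frac12$ belongs to $\Omega$. In particular $N$ is hyperbolic.

The vertical lines $\operatorname{Re}z=j$, $|j|\le k$, do not meet $\Omega$. Between two consecutive ones, $\Omega$ is contained in $\{|\operatorname{Im}z|<\frac12\}$. So the points $j+\frac12$ lie in distinct components of $\Omega$ with closure in the open disc. By Theorem 1.3(2), they give distinct components of $\mathrm{Def}(N)$.

The structure $X_{j+1/2}$ is a cone structure on $(M,K)$ with angle $2\pi(1+\eta(j+\frac12))$. The $k$ negative values of $j$ give the second assertion.

Taking $j=0$, we see that $\mathcal{HDS}(N)$ contains $(1+\eta/2)^{-1}\mu$. It does not contain $\mu$, because $\operatorname{Re}\widetilde Q_0(0)<0$. Hence it is not star-shaped. ∎
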